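\documentclass[12pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{natbib}
\setcitestyle{authoryear,open={(},close={)}}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{xcolor}
\usepackage{hyperref}
\hypersetup{citecolor=purple, colorlinks=true, linkcolor=blue}

\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Subpolynomial competitive ratios for online transportation with little spare capacity}
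\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the online transportation problem, requests arrive one at a time in a metric space and must be assigned irrevocably to sites of limited capacity. We study the competitive ratio when the online algorithm may exceed each capacity by a factor $1+\eps$, rounded up. We give a deterministic algorithm with ratio $\exp\bigl(O(\sqrt{\log(1/\eps)\log\log(1/\eps)})\bigr)$ in every metric space, whatever the number of sites and their capacities. The size-independent guarantees in the literature require at least twice the capacity. As an application, a single extra server per site yields a deterministic ratio that is independent of the number of sites and subpolynomial in the largest capacity.
\end{abstract}

\section{Introduction}\label{sec:intro}
An instance of the \emph{transportation problem} consists of a finite set $S$ of sites in a metric space $(X,d)$, an integer capacity $b_s\geq 1$ for each site, and requests $x_1,\dots,x_n\in X$ with $n\leq\sum_s b_s$. Its value is
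\begin{align}\label{eq:opt}
    \OPT\defeq\min\Bigl\{\sum_{t=1}^n d(x_t,s_t)\ :\ s_t\in S,\ \ \#\{t: s_t=s\}\leq b_s\text{ for all }s\in S\Bigr\}\,.
\end{align}
We think of the site $s$ as holding $b_s$ servers. In the \emph{online} problem the sites and capacities are known in advance, and $s_t$ must be chosen before $x_{t+1}$ is revealed. An algorithm is \emph{$R$-competitive} if its cost $\ALG$ is always at most $R\cdot\OPT$.

The best possible ratio grows with the size of the instance. With $m$ sites, no deterministic algorithm beats $2m-1$ \citep{KP93,KMV94}, and no randomized algorithm beats $\Omega(\log m)$ \citep[see][]{MNP06}. Both lower bounds use instances in which every last server is needed. This led \citet{KP00} to study the problem with \emph{resource augmentation}, where the online algorithm has somewhat more capacity than the optimum. The basic question is how much a small margin buys. If the algorithm may assign $\lceil(1+\eps)b_s\rceil$ requests to each site $s$, is there a function of $\eps$ alone such that
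\begin{align}\label{eq:question}
    \ALG\leq R(\eps)\,\OPT
\end{align}
in all metric spaces, and how slowly can it grow as $\eps\to0$?

Large margins are well understood. \citet{KP00} proved that a modified greedy algorithm has constant ratio when the capacities are doubled. The unmodified greedy algorithm has ratio $g/(g-2)$ when they are multiplied by $g\geq3$ \citep{CFFHT16,AAP23}. The latter bound degenerates at $g=2$, and neither analysis applies when $\eps<1$.

At the other extreme, \citet{CPU08} showed that one extra server per site is enough for a randomized ratio that is polylogarithmic in the number of sites. Their algorithm embeds the metric into a random tree, so a dependence on the number of sites remains no matter how much capacity is added. We are not aware of a published bound of the form \eqref{eq:question} for general metrics when $\eps<1$.

The purpose of this paper is to prove \eqref{eq:question} for every $\eps>0$, with a ratio that grows more slowly than any power of $1/\eps$.

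\subsection*{Contributions}
Our main theorem gives a deterministic algorithm that uses at most $\lceil(1+\eps)b_s\rceil$ servers at each site and satisfies
\begin{align}\label{eq:main_intro}
    \ALG\leq\exp\Bigl(O\bigl(\sqrt{\log(1/\eps)\log\log(1/\eps)}\bigr)\Bigr)\,\OPT\,;
\end{align}
see Corollary~\ref{cor:main}. There is no assumption on the metric, and the ratio does not involve the number of sites, the capacities, or the aspect ratio. Thus the cost of deciding online is $\eps^{-o(1)}$. We do not determine its exact order: the best lower bound we have is $\Omega(\log(1/\eps))$ (Remark~\ref{rmk:lower}).

As an application, suppose that the algorithm has just one extra server at each site, and let $b_{\max}\defeq\max_s b_s$. We obtain the deterministic bound
\begin{align*}
    \ALG\leq b_{\max}^{o(1)}\,\OPT\,,
\end{align*}
uniformly in the number of sites; see Section~\ref{sec:application}.

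The algorithm is a sequence of stages, one for each distance scale $r_j=K^jr_0$. A stage places what it can within its scale, using the room left by the earlier stages, and passes the rest on. There are two difficulties. First, a request that was placed far away can be dislodged again and again by later local requests. To limit this, displaced requests must be spread thinly, at densities $K^{-L},\dots,K^{-1},1$, where $K^L\approx1/\eps$. Second, the errors of one stage raise the optimum seen by the next, so the losses of successive stages multiply. If every density needed a stage of its own, about $L^2$ losses would multiply. We handle all the densities of a scale in a \emph{single} auction. An auxiliary matching decides, by Hall's condition, when the next density is opened, and a server that disappears at that moment is replaced by a virtual one which leads to the next density. The losses of the $L$ densities then add. Finally, a local form of the analysis shows that the spare capacity stops the multiplication after $O(L)$ scales. The resulting ratio is $K^{O(1)}L^{O(L)}$, and optimizing $K$ gives \eqref{eq:main_intro}.

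\section{Background on online transportation}\label{sec:background}
\subsection{Relocation}\label{sec:relocation}
For $Y\subseteq S$ and $\rho\geq0$ we write $Y^{\rho}\defeq\{s\in S: d(s,Y)\leq\rho\}$. We denote by $\delta_s\in\mathbb Z^S$ the indicator vector of the site $s$. Since $b_s$ is an integer,
\begin{align*}
    \lceil(1+\eps)b_s\rceil=b_s+\lceil\eps b_s\rceil\,.
\end{align*}
We call $b_s$ of the servers at $s$ \emph{regular}, and the other $\lceil\eps b_s\rceil\geq1$ \emph{spare}.

It is convenient to let the algorithm change its mind. In a \emph{relocating algorithm}, each request creates a \emph{unit} at its location. The algorithm may move any unit at any time, paying the distance traveled. When it has finished with a request, the number of units at each site must respect the capacity. The following reduction is standard \citep[see, e.g.,][]{BBGN14,AMPU25}, and we include a proof in Appendix~\ref{sec:reduction}.

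\begin{lemma}\label{lem:reduction}
Suppose that a deterministic relocating algorithm has cost at most $R\cdot\OPT$ whenever all requests lie in $S$. Then there is a deterministic online algorithm with the same capacities and cost at most $(2R+1)\OPT$ for arbitrary requests.
\end{lemma}

\subsection{An auction with rejections}\label{sec:auction}
Our basic subroutine is a variant of the auction of \citet{Ber88}. An edge counts twice its weight when it is chosen and once while it is held. This asymmetry is the net-cost rule of \citet{Rag16}.

Fix a \emph{budget} $r>0$. There are \emph{bidders} and \emph{slots}, each located at a site. A bidder $u$ arrives with a fixed finite \emph{list} of slots, and with weights $w(u,v)\geq0$ satisfying
\begin{align}\label{eq:geometry}
    d(u,v)\leq2w(u,v)\qquad\text{for every $v$ on the list of $u$}\,.
\end{align}
Here and below we identify a bidder or a slot with its location in expressions such as $d(u,v)$, $\delta_u$, and $u\in Y$. Each slot $v$ has a price $p(v)$, initially zero, and at most one \emph{holder}. Slots may be created, and they may be deleted, in which case the holder becomes unassigned.

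An unassigned bidder $u$ finds an undeleted slot $v$ on its list that minimizes
\begin{align}\label{eq:bid}
    p(v)+2w(u,v)\,.
\end{align}
If there is none, or if the minimum exceeds $r$, then $u$ is \emph{rejected} and never bids again. Otherwise $u$ \emph{bids}: it becomes the holder of $v$, the price $p(v)$ rises by $w(u,v)$, and the previous holder, if any, becomes unassigned. The auction is \emph{settled} when every bidder is a holder or has been rejected.

Prices never decrease and never exceed $r$. A slot that has been held remains held until it is deleted, so an undeleted slot without a holder has price zero.

\subsubsection*{Related work on online matching}
\paragraph{Exact capacities.} When all capacities equal one, the problem is online metric matching. Tree embeddings give randomized ratios $O(\log^3m)$ \citep{MNP06} and $O(\log^2m)$ \citep{BBGN14}, and the primal-dual algorithm of \citet{Rag16} adapts to the geometry of the sites \citep{NR17}. For general capacities, \citet{HI24} gave a deterministic $O(m)$-competitive algorithm, and \citet{AMPU25} showed that the optimal deterministic ratio is $2m-1$. See \citet{SDR26} and \citet{Jea26} for further recent algorithms.

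\paragraph{Matching with replacements.} In the unweighted analogue of relocation, one maintains a maximum matching under vertex arrivals and counts the changes \citep{BLSZ14,BHR19}. We use a familiar observation from that literature: after a search for an augmenting path has failed, no later augmenting path enters the region it explored.

\subsection{A local comparison inequality}\label{sec:local}
The usual analysis of an auction compares its total cost with that of any other assignment. We need the same comparison in every region of the metric space. In a settled auction, define the \emph{charge} of a bidder $u$ by
\begin{align*}
    g(u)\defeq\begin{cases} w(u,v)&\text{if $u$ holds $v$}\,,\\ r&\text{if $u$ is rejected}\,.\end{cases}
\end{align*}
A \emph{reference} is a partial injective map $u\mapsto v^*(u)$ such that $v^*(u)$ is an undeleted slot on the list of $u$ and $2w(u,v^*(u))\leq r$. We set $\beta(u)\defeq2w(u,v^*(u))$, and $\beta(u)\defeq r$ if $v^*(u)$ is undefined.

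\begin{lemma}\label{lem:local}
In a settled auction, for every reference and every $Y\subseteq S$,
\begin{align*}
    \sum_{u\in Y}g(u)\leq2\sum_{u\in Y^{11r}}\beta(u)\,.
\end{align*}
\end{lemma}
\begin{proof}
Let $q(u)$ be the price of the slot held by $u$, or zero if $u$ is rejected. For a holder, $g(u)+q(u)$ is the minimum of \eqref{eq:bid} at the time of its last bid. Since prices only rise, every bidder satisfies $g(u)+q(u)\leq r$ and
\begin{align*}
    g(u)+q(u)\leq p(v)+2w(u,v)\qquad\text{for all undeleted $v$ on its list}\,.
\end{align*}
Let $u^+$ be the holder of $v^*(u)$. If $v^*(u)$ is undefined or has no holder, then $u^+$ is undefined and we put $q(u^+)\defeq0$. In all cases,
\begin{align}\label{eq:telescope}
    g(u)+q(u)\leq\beta(u)+q(u^+)\,.
\end{align}
The map $u\mapsto u^+$ is injective, so it splits the bidders into directed paths and cycles. By \eqref{eq:geometry}, we have $d(u,u^+)\leq\beta(u)+2g(u^+)$.

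We partition the bidders into blocks. A path or cycle with $\sum\beta<r$ is a single block, and summing \eqref{eq:telescope} over it gives $\sum g\leq\sum\beta$. Because $\beta\leq r$, every other path or cycle can be cut into blocks of consecutive bidders with $r\leq\sum\beta<3r$. On such a block, \eqref{eq:telescope} gives $\sum g\leq\sum\beta+r$. Hence every block satisfies $\sum g\leq2\sum\beta$, and has diameter at most $\sum\beta+2\sum g\leq11r$. It remains to sum over the blocks that meet $Y$.
\end{proof}

\section{Main results}\label{sec:main}
We first state our bound with the scale ratio $K$ left free.

\begin{theorem}[Online transportation with spare capacity]\label{thm:main}
Let $\eps\in(0,1]$, and let $J,L\geq1$ be integers such that $K\defeq2^J$ and $B\defeq16L+33$ satisfy
\begin{align*}
    K^L\geq1/\eps\qquad\text{and}\qquad K\geq B^2\,.
\end{align*}
There is a deterministic online algorithm that, in every metric space, assigns at most $\lceil(1+\eps)b_s\rceil$ requests to each site $s$ and satisfies
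\begin{align*}
    \ALG\leq700\,JLK^3B^{2L+8}\,\OPT\,.
\end{align*}
\end{theorem}

The bound announced in the introduction follows by balancing the two parameters.

\begin{corollary}[A subpolynomial ratio]\label{cor:main}
There is a universal constant $C$ such that, for every $\eps\in(0,1/4]$, there is a deterministic online algorithm with capacities $\lceil(1+\eps)b_s\rceil$ and competitive ratio at most
\begin{align*}
    \exp\Bigl(C\sqrt{\log(1/\eps)\log\log(1/\eps)}\Bigr)\,.
\end{align*}
\end{corollary}
\begin{proof}
Put $\lambda\defeq\log_2(1/\eps)$, $J\defeq\lceil\sqrt{\lambda\log_2\lambda}\,\rceil$, and $L\defeq\lceil\lambda/J\rceil$. Then $K^L\geq1/\eps$, and $K\geq B^2$ once $\eps$ is below a universal constant $\eps_0$. Both $J$ and $L\log B$ are $O(\sqrt{\lambda\log\lambda})$. For $\eps>\eps_0$, use the algorithm for $\eps_0$.
\end{proof}

\begin{remark}[A lower bound]\label{rmk:lower}
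The usual example on a star shows that the ratio is $\Omega(\log(1/\eps))$, even for randomized algorithms. Let $\eps\leq1/4$, $b\defeq\lfloor1/\eps\rfloor$, and $m\defeq\lfloor b/2\rfloor$. The sites are the $m$ leaves of a star with unit edges. Each has capacity $b$, so the online capacity is $b+1$. Issue $b$ requests at the center, followed by $m-1$ batches of $b$ requests at distinct leaves chosen in uniformly random order. Then $\OPT=b$.

Before the $i$th batch, the $m-i+1$ leaves not yet chosen carry at least $ib-(i-1)(b+1)\geq b/2$ requests. If the next leaf carries $\ell$ of them, then at least $\ell-1$ requests of the batch travel distance two. The expected cost is therefore at least
\begin{align*}
    b+\sum_{i=1}^{m-1}\Bigl(\frac{b}{m-i+1}-2\Bigr)\geq b\sum_{i=2}^m\frac1i\,.
\end{align*}
\end{remark}

\subsection{The algorithm}\label{sec:algorithm}
By Lemma~\ref{lem:reduction}, we may assume that the requests lie in $S$ and that relocation is allowed. We may also assume that $|S|\geq2$. Let $r_0$ be the smallest distance between distinct sites, let $r_j\defeq K^jr_0$, and let $j_*$ be the least integer with
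\begin{align}\label{eq:jstar}
    B^{j_*-1}>\frac{2\diam(S)}{r_0}\sum_sb_s\,.
\end{align}

The regular servers are managed by \emph{stages} $0,1,\dots,j_*$. The \emph{room} of stage $j$ at the site $s$ is $h_j(s)$, where $h_0(s)\defeq b_s$ and
\begin{align*}
    h_{j+1}(s)\defeq h_j(s)-\#\{\text{units that stage $j$ keeps at $s$}\}\,.
\end{align*}
We will see that each $h_j(s)$ is nonnegative and nonincreasing in time. Stage $0$ keeps a request at its own site $s$ if it keeps fewer than $b_s$ units there, and rejects it otherwise. A unit rejected by stage $j-1$ becomes a \emph{token of level $j$}. The \emph{location} of a token always means the site at which it was rejected.

\paragraph{Spare servers.} A token of level $j\leq j_*$ looks for a spare server within distance $r_j$ of its location that is empty or is occupied by a token of level less than $j$. If there is one, the token takes it. The previous occupant, if any, returns to its own location and repeats its search. If there is none, the token \emph{enters} stage $j$. Tokens of level $j_*+1$ are set aside, and we will prove that there are none.

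\medskip
Each stage handles its events one at a time. An event is either the entry of a token or a unit decrease of the room at some site. We now describe a stage $j\geq1$, writing $r=r_j$ and $h=h_j$. It runs the auction of Section~\ref{sec:auction} with budget $r$, and uses the radii
\begin{align*}
    \rho_a\defeq2^{a-1}r/K\qquad(a=1,\dots,J)\,,
\end{align*}
which range from $r/K$ to $r/2$.

\paragraph{Real slots.} At the site $s$ there are $h(s)$ \emph{plain} slots. When $h(s)$ decreases, we delete a plain slot at $s$, choosing one without a holder if possible. Let $f(s)$ be the number of undeleted plain slots at $s$ without a holder. It starts at $b_s$ and only decreases, one step at a time.

In addition, initially there is a \emph{thin} slot at $s$ for each number $i\in\{1,\dots,b_s\}$ such that
\begin{align*}
    i\equiv aK^{k-1}\pmod{K^k}\qquad\text{for some }a\in\{1,\dots,J\},\ k\in\{1,\dots,L\}\,.
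\end{align*}
Since $J<K$, the pair $(a,k)$ is determined by $i$, and we call it the \emph{type} of the slot. Among any $K^k$ consecutive integers, exactly one has type $(a,k)$. The thin slot numbered $i$ \emph{expires} when $f(s)$ drops from $i$ to $i-1$. We regard a plain slot as having type $(a,0)$ for every $a$.

A slot is \emph{real} if it is an undeleted plain slot or an unexpired thin slot. The stage keeps one unit on each real slot that has a holder. There will also be \emph{virtual} slots, which keep no units and are never deleted.

\paragraph{Bidders.} When a token $c$ enters, we create $J$ virtual slots $v_{c,1},\dots,v_{c,J}$ at its location, and call $\textsc{Open}(c,a,L,v_{c,a})$ for each $a$. Then $c$ joins the auction as a bidder whose list consists of these $J$ slots, with $w(c,v_{c,a})\defeq\rho_a$.

The other bidders are \emph{proxies}. A proxy of $c$ has the same location as $c$, a type $(a,k)$ with $0\leq k\leq L$, and a virtual slot at that location called its \emph{home}. Its \emph{range} at a given time is the set of real slots of type $(a,k)$ within distance $\rho_a$. Ranges only shrink. The list of a proxy consists of its home, with weight zero, and of its range at the time of its creation, with weight $\rho_a$.

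For each type $(a,k)$ with $k\geq1$ we maintain an auxiliary matching $M_{a,k}$, which matches some of the proxies of that type to distinct slots in their ranges. These matchings are only bookkeeping. They are separate from the assignment in the auction, and changing them moves no unit.

\paragraph{The procedure $\textsc{Open}(c,a,k,v)$.} If $k\geq1$ and no augmenting path extends $M_{a,k}$ to a new proxy of $c$ of type $(a,k)$, we say that \emph{$c$ fails at $(a,k)$}, and we call $\textsc{Open}(c,a,k-1,v)$ instead. Otherwise we create a proxy of $c$ of type $(a,k)$ with home $v$, and if $k\geq1$ we augment $M_{a,k}$ to cover it. If $v$ has no holder, the proxy bids at once. It then takes $v$, for which \eqref{eq:bid} is zero. If $v$ has a holder, the proxy is an unassigned bidder.

\paragraph{Expiry.} Suppose that a thin slot $v$ of type $(a,k)$ expires. If $v$ is not covered by $M_{a,k}$, or if its partner in $M_{a,k}$ can be rematched along an augmenting path, we update $M_{a,k}$ and delete $v$ from the auction. Otherwise its partner, a proxy of some token $c$, leaves $M_{a,k}$, and again we say that \emph{$c$ fails at $(a,k)$}. The proxy remains a bidder. The slot $v$ is then \emph{converted} rather than deleted: it becomes a virtual slot at the location of $c$, retaining its price, its holder, and its place on all lists. We then call $\textsc{Open}(c,a,k-1,v)$.

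\medskip
Expiries are processed as soon as they occur, and after each event the auction runs until it is settled. Condition \eqref{eq:geometry} always holds. Indeed, a listed pair is at distance at most its weight when it is listed, and a conversion moves a slot of type $(a,k)$ only once, by at most $\rho_a$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
The proof has three steps. We bound the cost of a stage by the number of its tokens. We then compare the charges of a stage with any placement of its tokens. Finally, we construct such a placement from the optimum and the earlier stages.

We begin by checking that a stage is well defined. Positive weights are at least $r/K$, so each slot receives at most $K$ bids of positive weight. A bid of weight zero on a slot comes from the unique proxy whose home it is, and between two such bids there is one of positive weight. Each token has at most one proxy of each type. Hence the auction settles after finitely many bids.

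The room left for the next stage is
\begin{align*}
    h_{j+1}(s)=f(s)-\#\{\text{unexpired thin slots at $s$ with a holder}\}\geq0\,.
\end{align*}
The subtracted count decreases only by an expiry. At most one slot expires each time $f(s)$ drops by one, so $h_{j+1}(s)$ is nonincreasing, as promised.

Units move as follows. Every unassigned bidder carries one unit, except for a new proxy that takes its home at once. When $u$ bids on $v$, its unit travels to $v$. If $v$ had no holder, then $v$ is real and the unit stays there. Otherwise the unit travels on to the previous holder. When a real slot with a holder is deleted, its unit travels to the holder. When such a slot is converted, its unit travels to the new proxy. The unit of a rejected bidder becomes a token of the next level at the location of that bidder.

Let $\In_j,\Out_j,U_j\in\mathbb Z^S$ count, by location, the tokens that have entered stage $j$, the units it has rejected, and the units it keeps. The virtual slots are exactly the homes of the proxies, each is located with its proxy, and all of them have holders. Therefore, in a settled state,
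\begin{align}\label{eq:divergence}
    \sum_{u\text{ holds }v}(\delta_u-\delta_v)=\In_j-\Out_j-U_j\,.
\end{align}
This also holds for stage $0$, with an empty sum and with $\In_0$ counting all requests. In particular, a stage rejects no more units than it receives.

\begin{prop}[Cost of a stage]\label{prop:cost}
Suppose that $T$ tokens enter stage $j\geq1$. Let $Z$ be the set of sites within distance $r_j$ of one of them, and let $N\defeq\sum_{s\in Z}\lceil\eps b_s\rceil$. Then the stage moves its units a total distance of at most $10JLKr_j(T+N)$.
\end{prop}
\begin{proof}
Consider a bid of weight $w$. By \eqref{eq:geometry}, the bidder's unit travels at most $2w$ to the slot. If the bidder later loses the slot, a unit travels at most $2w$ back to it. If the slot is converted while this bidder holds it, a unit travels at most $w$ to the new proxy. This accounts for all movement. The weights of all bids add up to the sum of the prices of all slots, deleted or not. Thus the total distance is at most $5r_j$ times the number of slots that appear on some list. We show that there are at most $2JLK(T+N)$ such slots.

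There are $JT$ slots $v_{c,a}$. Every other listed slot was originally a real slot at a site of $Z$, and $|Z|\leq N$. For each $a$, the number of slots of type $(a,L)$ in $Z$ is at most $\sum_{s\in Z}\lceil b_s/K^L\rceil\leq N$.

To count the remaining types, fix $(a,k)$ with $k\geq1$. Whenever a token fails at $(a,k)$, \emph{mark} all real slots reached by the unsuccessful search for an augmenting path. These include all real slots of type $(a,k)$ within distance $\rho_a$ of the token. We claim that
\begin{align}\label{eq:marked}
    \text{at most $T$ slots of type $(a,k)$ are ever marked.}
\end{align}
The following invariant holds: every marked real slot is covered by $M_{a,k}$, and the entire range of its partner is marked. An unsuccessful search preserves it, since the search reaches only covered slots and explores the ranges of their partners. An alternating path that visits a marked slot stays among marked slots from then on, so no augmenting path visits one. Consequently a marked slot keeps its partner until it expires. At that moment the partner cannot be rematched, and it leaves $M_{a,k}$ for good. Distinct marked slots therefore have distinct partners. There are at most $T$ proxies of type $(a,k)$, which proves \eqref{eq:marked}.

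Now let $s$ be a site at which a slot of type $(a,k-1)$ is listed, and consider the first proxy that lists one. When $k=1$, we consider only the first proxy that lists a plain slot at $s$, and we count $s$ only for the index $a$ of that proxy. A proxy of type $(a,k-1)$ is created immediately after its token fails at $(a,k)$. At this moment, therefore, all real slots of type $(a,k)$ at $s$ are marked. If there are $n_s$ of them, then
\begin{align*}
    f(s)<K^k(n_s+1)\,.
\end{align*}
It follows that there are at most $K(n_s+1)$ real slots of type $(a,k-1)$ at $s$. For $k=1$ this uses that no plain slot at $s$ has yet been held, so that there are exactly $f(s)$ of them. No real slot is created later, and $\sum_sn_s\leq T$ by \eqref{eq:marked}. The pair $(a,k)$ thus accounts for at most $K(T+N)$ listed slots. The total is at most $JT+JN+JLK(T+N)\leq2JLK(T+N)$.
\end{proof}

From now on, all quantities refer to the state after the last request. For $Y\subseteq S$, let
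\begin{align*}
    m_j(Y)\defeq\sum_{u\in Y}g(u)\quad(j\geq1)\,,\qquad m_0(Y)\defeq r_0\sum_{s\in Y}\Out_0(s)\,,
\end{align*}
where the first sum is over the bidders of stage $j$. Every token of level $j+1$ located in $Y$ contributes $r_j$ to $m_j(Y)$. The next proposition is where the conversion of slots is used.

\begin{prop}[Charges of a stage]\label{prop:charge}
Let $j\geq1$, and let $\sigma$ map the tokens that entered stage $j$ to sites, with at most $h_j(s)$ tokens mapped to each site $s$. Then, for every $Y\subseteq S$,
\begin{align*}
    m_j(Y)\leq8(L+2)\sum_{c\in Y^{11r_j}}\Bigl(r_{j-1}+\min\{d(c,\sigma(c)),r_j\}\Bigr)\,,
\end{align*}
where the sum is over the tokens that entered stage $j$.
\end{prop}
\begin{proof}
We build a reference for Lemma~\ref{lem:local}, writing $r=r_j$. There are $h_j(s)$ undeleted plain slots at each site $s$, so we can reserve a distinct one at $\sigma(c)$ for every token $c$.

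Suppose that $d(c,\sigma(c))\leq r/2$. Let $a$ be the least index with $\rho_a\geq d(c,\sigma(c))$, and let $u_1,\dots,u_\ell$ be the proxies of $c$ with this index, in order of creation. Then $\ell\leq L+1$, and the home of $u_1$ is $v_{c,a}$. Set $v^*(c)\defeq v_{c,a}$. For $i<\ell$, let $v^*(u_i)$ be the home of $u_{i+1}$. This slot was the last partner of $u_i$ in its auxiliary matching, so it is on the list of $u_i$, and it was converted rather than deleted. If $u_\ell$ has type $(a,k)$ with $k\geq1$, then it is still covered by $M_{a,k}$, and we let $v^*(u_\ell)$ be its partner. If it has type $(a,0)$, we let $v^*(u_\ell)$ be the plain slot reserved for $c$. Every other proxy of $c$ is mapped to its home.

If $d(c,\sigma(c))>r/2$, we leave $v^*(c)$ undefined and map all proxies of $c$ to their homes.

The map $v^*$ is injective. Each virtual slot is used by its own proxy or by the predecessor of that proxy in the sequence $c,u_1,\dots,u_\ell$, and not by both. The thin slots used are distinct because each $M_{a,k}$ is a matching, and the plain slots are distinct by construction. Moreover, $2\rho_a\leq r$.

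In the first case, the values of $\beta$ on $c$ and its proxies add up to at most $2(L+2)\rho_a$, and $\rho_a\leq r/K+2d(c,\sigma(c))$. In the second case they add up to $r\leq2\min\{d(c,\sigma(c)),r\}$. In both cases the sum is at most
\begin{align*}
    4(L+2)\bigl(r/K+\min\{d(c,\sigma(c)),r\}\bigr)\,.
\end{align*}
A token and its proxies share a location, so Lemma~\ref{lem:local} gives the claim.
\end{proof}

Fix an optimal assignment $(s_t^*)$ in \eqref{eq:opt}, and let $d_t\defeq d(x_t,s_t^*)$. The influence of an optimal edge of length $z$ on stage $j$ will be measured by
\begin{align}\label{eq:omega}
    \omega_j(z)\defeq\sum_{i=0}^jB^{j-i+1}\min\{z,r_i\}\,.
\end{align}

\begin{prop}[Propagation across scales]\label{prop:propagation}
For every $0\leq j\leq j_*$ and every $Y\subseteq S$,
\begin{align*}
    \sum_{i=0}^jm_i(Y)\leq\sum_{t\,:\,x_t\in Y^{26r_j}}\omega_j(d_t)\,.
\end{align*}
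\end{prop}
\begin{proof}
Stage $0$ rejects exactly the requests at $s$ in excess of $b_s$. The optimum sends at least that many requests from $s$ to other sites, each over a distance of at least $r_0$. This proves the case $j=0$.

Let $j\geq1$. Form a directed multigraph on $S$ with an edge $x_t\to s_t^*$ for every request, and an edge $v\to u$ whenever $u$ holds $v$ in one of the stages $1,\dots,j-1$. By \eqref{eq:divergence}, its vector of out-degrees minus in-degrees is
\begin{align*}
    \In_0-\sum_t\delta_{s_t^*}-\sum_{i<j}(\In_i-\Out_i-U_i)\ \geq\ \In_j-b+\sum_{i<j}U_i\ =\ \In_j-h_j\,,
\end{align*}
where we used $\In_{i+1}\leq\Out_i$ and $\sum_t\delta_{s_t^*}\leq b$ coordinatewise. Hence the tokens that entered stage $j$ can be routed along edge-disjoint directed walks, with at most $h_j(s)$ walks ending at each site $s$. To see this, take the tokens in turn. A token stops at the first site whose quota $h_j(s)$ is not yet used up. At any other site, the displayed inequality guarantees an unused outgoing edge. Let $\sigma(c)$ be the endpoint of the walk of $c$.

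Write $|e|$ for the length of an edge. Following the walk of $c$ until it ends or its length reaches $r_j$, we see that $\min\{d(c,\sigma(c)),r_j\}$ is at most the sum of $\min\{|e|,r_j\}$ over those edges of the walk whose tail is within distance $r_j$ of $c$. For $c\in Y^{11r_j}$, these tails lie in $Y^{12r_j}$. An edge $v\to u$ from an earlier stage has length at most $2g(u)\leq r_j$, so its bidder $u$ lies in $Y'\defeq Y^{13r_j}$. Finally, the term $r_{j-1}$ in Proposition~\ref{prop:charge} is the contribution of the rejection of $c$ to $m_{j-1}(Y')$. Since the walks are edge-disjoint, that proposition gives
\begin{align*}
    m_j(Y)\leq16(L+2)\Bigl(\sum_{t\,:\,x_t\in Y'}\min\{d_t,r_j\}+\sum_{i<j}m_i(Y')\Bigr)\,.
\end{align*}
As $B=16(L+2)+1$, we obtain
\begin{align*}
    \sum_{i\leq j}m_i(Y)\leq B\sum_{t\,:\,x_t\in Y'}\min\{d_t,r_j\}+B\sum_{i<j}m_i(Y')\,.
\end{align*}
The claim follows by induction, because $13r_j+26r_{j-1}\leq26r_j$ and $\omega_j(z)=B\min\{z,r_j\}+B\omega_{j-1}(z)$.
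\end{proof}

The weights $\omega_j(z)$ grow geometrically in $j$, so Proposition~\ref{prop:propagation} cannot simply be summed over the scales. Its locality is what saves us. The optimal edges that are very short compared with $r_j$, and that lie near a token entering stage $j$, are paid for by the spare servers which that token found occupied.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:propagation}, \eqref{eq:jstar}, and $K\geq B^2$,
\begin{align*}
    m_{j_*}(S)\leq2nB^{j_*+1}\diam(S)<B^{2j_*}r_0\leq r_{j_*}\,.
\end{align*}
Thus the last stage rejects nothing. The same holds for every prefix of the request sequence, so the algorithm always respects the capacities $b_s+\lceil\eps b_s\rceil$.

For $1\leq j\leq j_*$, let $N_j$ be the number of tokens of level $j$, and let $T_j$ be the number of those that enter stage $j$. Let $X_j$ be the set of locations of the latter, and put $Z_j\defeq X_j^{r_j}$. We have $N_{j+1}\leq T_j\leq N_j$. At the end, the number of spare servers occupied by tokens of level at least $j$ is therefore
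\begin{align*}
    \sum_{i\geq j}(N_i-T_i)\leq N_j\,.
\end{align*}
When a token enters stage $j$, all spare servers within distance $r_j$ are occupied by tokens of level at least $j$. The level of the occupant of a spare server only increases. Hence
\begin{align}\label{eq:spare}
    \sum_{s\in Z_j}\lceil\eps b_s\rceil\leq N_j\,.
\end{align}
For the same reasons, tokens of level $j$ take a spare server at most $N_j$ times, and each such trip costs at most $2r_j$, including the return. Together with Proposition~\ref{prop:cost} and \eqref{eq:spare}, this bounds the total cost of the relocating algorithm by
\begin{align}\label{eq:total}
    21JLK\sum_{j\geq1}r_jN_j\,.
\end{align}

Put $P\defeq2L+8$. Consider a request with $d_t>0$, and let $q\geq0$ be such that $r_q\leq d_t<r_{q+1}$. From \eqref{eq:omega} and $K\geq2B$,
\begin{align}\label{eq:omega_bounds}
    \omega_j(d_t)\leq2Br_j\quad(j\leq q)\,,\qquad\omega_j(d_t)\leq3B^{j-q+1}d_t\quad(j>q)\,.
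\end{align}
Call the request \emph{light at $j$} if $j\geq q+P$, and \emph{heavy at $j$} otherwise. Requests with $d_t=0$ are light at every $j$. A request that is light at $j$ satisfies $d_t\leq r_j$ and
\begin{align}\label{eq:light}
    \omega_j(d_t)\leq3BK(B/K)^{P}r_j\leq3BK^{-L-3}r_j\leq\frac{\eps r_j}{2K}\,.
\end{align}
Let $\Omega_j$ be the sum of $\omega_j(d_t)$ over the requests that are heavy at $j$. Summing \eqref{eq:omega_bounds} over $j<q+P$ gives
\begin{align}\label{eq:heavy}
    \sum_{j\geq0}\Omega_j\leq(4B+6B^P)\sum_td_t\leq7B^P\,\OPT\,.
\end{align}

Now apply Proposition~\ref{prop:propagation} to stage $j-1$ and the set $X_j$:
\begin{align*}
    r_{j-1}T_j\leq m_{j-1}(X_j)\leq\sum_{t\,:\,x_t\in X_j^{26r_{j-1}}}\omega_{j-1}(d_t)\,.
\end{align*}
If a request in this sum is light at $j-1$, then $s_t^*$ is within distance $27r_{j-1}\leq r_j$ of $X_j$, so $s_t^*\in Z_j$. By \eqref{eq:spare}, there are at most $\sum_{s\in Z_j}b_s\leq N_j/\eps$ such requests. With \eqref{eq:light}, we get $r_{j-1}T_j\leq r_{j-1}N_j/(2K)+\Omega_{j-1}$. Multiplying by $K^2$ and using $N_{j+1}\leq T_j$ yields
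\begin{align*}
    r_{j+1}N_{j+1}\leq\tfrac12r_jN_j+K^2\Omega_{j-1}\,.
\end{align*}
Also $r_1N_1=Km_0(S)\leq K\,\OPT$. Summing over $j$ and using \eqref{eq:heavy}, we find
\begin{align*}
    \sum_{j\geq1}r_jN_j\leq2K\,\OPT+14K^2B^P\,\OPT\leq16K^2B^P\,\OPT\,.
\end{align*}
By \eqref{eq:total}, the relocating algorithm has ratio at most $336JLK^3B^{2L+8}$. Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\section{Application: One extra server per site}\label{sec:application}
We turn to the model of \citet{CPU08}, in which the online algorithm has $b_s+1$ servers at the site $s$. Their guarantee for general metrics is randomized and depends on the number of sites, but not on the capacities. Corollary~\ref{cor:main} gives a deterministic guarantee with the opposite dependence.

\begin{theorem}[One extra server]\label{thm:extra}
Suppose that $b_s\leq b_{\max}$ for all $s$, where $b_{\max}\geq4$. With one extra server per site, there is a deterministic online algorithm whose competitive ratio in every metric space is at most
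\begin{align*}
    \exp\Bigl(C\sqrt{\log b_{\max}\,\log\log b_{\max}}\Bigr)\,.
\end{align*}
\end{theorem}
\begin{proof}
Take $\eps\defeq1/b_{\max}$ in Corollary~\ref{cor:main}, so that $\lceil\eps b_s\rceil=1$ for every $s$.
\end{proof}

For example, with $m$ sites whose capacities are polylogarithmic in $m$, the ratio is $(\log m)^{o(1)}$. Without the extra servers it is at least $2m-1$ for deterministic algorithms, and $\Omega(\log m)$ for randomized ones.

\begin{remark}[Divisible requests]
If a request may be split among several sites, then no rounding of the capacities is needed. Cut each request into $Q\defeq\lceil2/\eps\rceil$ equal pieces, and apply Corollary~\ref{cor:main} with capacities $Qb_s$ and parameter $\eps/2$. Since $\lceil(1+\eps/2)Qb_s\rceil\leq(1+\eps)Qb_s$, the mass sent to $s$ is at most $(1+\eps)b_s$, and \eqref{eq:main_intro} still holds.
\end{remark}

\section{Conclusion}
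We have shown that an $\eps$ fraction of spare capacity makes the competitive ratio of online transportation independent of the instance, and that the ratio is $\eps^{-o(1)}$ in all metric spaces, even for deterministic algorithms. The bound still contains a factor $O(L)$ for each of $O(L)$ consecutive scales. Whether these losses can also be made to add, which would give a ratio polylogarithmic in $1/\eps$, remains open.

\appendix

\section{Proof of the reduction}\label{sec:reduction}
For $\xi\in\mathbb Z^S$ with $\sum_s\xi(s)=0$, let $\|\xi\|$ be the least cost of transporting the positive part of $\xi$ to its negative part. This quantity satisfies the triangle inequality, and it is attained by an integral plan.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Suppose first that the requests lie in $S$. We simulate the relocating algorithm, and let $\nu_t$ be its load vector after $t$ requests. Let $\mu_{t-1}$ be our own load vector, and put $\xi\defeq\mu_{t-1}+\delta_{x_t}-\nu_t$. If $\xi(x_t)\leq0$, we choose $s_t\defeq x_t$. Otherwise we let $s_t$ be the destination of a unit leaving $x_t$ in an optimal integral plan for $\xi$. In both cases $\mu_{t-1}(s_t)<\nu_t(s_t)$, so the choice respects the capacities. Moreover,
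\begin{align*}
    d(x_t,s_t)+\|\mu_t-\nu_t\|\leq\|\xi\|\leq\|\mu_{t-1}-\nu_{t-1}\|+\|\nu_{t-1}+\delta_{x_t}-\nu_t\|\,.
\end{align*}
The last term is at most what the relocating algorithm pays for the $t$th request. Summing over $t$ shows that our cost is at most its cost.

For general requests, apply this procedure to the nearest sites $\hat x_t$. We have $\sum_td(x_t,\hat x_t)\leq\OPT$, so the optimum for the requests $\hat x_t$ is at most $2\,\OPT$. The total cost is at most $\OPT+2R\,\OPT$.
\end{proof}

\end{document}
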